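\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{coro*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Squeezing tubular neighborhoods]{Contact squeezing and non-squeezing of tubular neighborhoods}
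\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed contact submanifold of dimension at least three and codimension at least four has a neighborhood that can be contactly squeezed into any other one. We also show that large tubes around the cosphere bundle of a non-simply connected manifold cannot be squeezed into small ones. The two regimes found by Eliashberg, Kim and Polterovich for the circle thus persist in higher dimensions, even in the absence of positive loops of contactomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
For $w=x+iy\in\C^k$ we write $\rho(w):=\pi|w|^2$, and we put $\lambda:=\frac12\sum(x_jdy_j-y_jdx_j)$. Let $(M,\ker\alpha)$ be a closed contact manifold. Whenever $M$ is a contact submanifold with trivial conformal symplectic normal bundle, a neighborhood of it is modeled on a neighborhood of $M\times\{0\}$ in $(M\times\C^k,\ker(\alpha+\lambda))$. This model contains the tubes and the cylinders
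\[N(R):=M\times\{\rho(w)\leq R\},\qquad Z(R):=M\times\{\rho(w_1)\leq R\}.\]
We say that a subset of a contact manifold can be \emph{squeezed} into another one if it is sent there by the time-one map of a compactly supported contact isotopy.\\

Does the size $R$ of a tube have a meaning in contact topology? For $M=\R/\Z$ the answer depends on the scale. Eliashberg, Kim and Polterovich \cite{EKP} proved that $N(R)$ cannot be squeezed into $Z(r)$ when an integer lies between $r$ and $R$, and that for $k\geq2$ all tubes of size less than $1$ can be squeezed into one another. For $\dim M\geq 3$ the role of the size was brought out by Niederkr\"uger and Presas \cite{NP}, and what is known concerns overtwisted $M$. In that case large tubes are overtwisted \cite{CMP}, whereas small ones are tight under a mild assumption on the normal bundle \cite{HMP}. To our knowledge it has remained open whether sufficiently small tubes can be told apart, and whether the size of large tubes matters around a fillable manifold such as $S^*\T^n$. We answer both questions, the first one in codimension at least four.

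Given a closed connected Riemannian manifold $X$ and $v\in\pi_1(X)$, let $\ell(v)$ be the length of a shortest loop in the free homotopy class of $v$.

\begin{thm}\label{thm:rigid}
Let $M=S^*X$ be the unit cosphere bundle with its canonical contact form and let $k\geq1$. If $r<\ell(v)<R$ for some non-trivial $v\in\pi_1(X)$, then $N(R)$ cannot be squeezed into $Z(r)$, and in particular not into $N(r)$.
\end{thm}

No periodicity of the Reeb flow is assumed. For $n\geq2$ the manifold $S^*\T^n$ does not even admit a positive loop of contactomorphisms \cite{CN}, and yet the size of its large tubes is detected with an error that tends to zero.

\begin{coro*}
Let $M=S^*\T^n$, where $\T^n=\R^n/\Z^n$ is flat and $n\geq2$. For every $r\geq1$ the tube $N(r+2/\sqrt r)$ cannot be squeezed into $Z(r)$.
\end{coro*}

\begin{proof}[Proof of the Corollary]
Let $a=\lfloor r\rfloor$ and let $b$ be the least positive integer with $a^2+b^2>r^2$. Then $(b-1)^2\leq r^2-a^2<2r$, so that $a^2+b^2\leq r^2+2b-1\leq r^2+4\sqrt r$. Theorem \ref{thm:rigid} applies to $v=(a,b,0,\dots,0)$.
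\end{proof}

At small scale the opposite happens. Here nothing is assumed about the contact structure of $M$ or about its normal bundle.

\begin{thm}\label{thm:flex}
Let $M$ be a closed contact submanifold of a cooriented contact manifold $(V,\xi)$, of dimension at least $3$ and codimension at least $4$. There is a neighborhood of $M$ that can be squeezed into every neighborhood of $M$, by isotopies compactly supported in $V\setminus M$.
\end{thm}

Applied to $V=M\times\C^k$, $k\geq2$, the theorem gives a constant $R_0>0$ depending only on $(M,\alpha)$ and $k$ with the following property. \emph{Every} contact embedding of $M$ with trivial normal bundle of rank $2k$, into any contact manifold, extends to a contact embedding of $N(R_0)$. Indeed it extends to some $N(r)$ by the neighborhood theorem \cite[Theorem 2.5.15]{Geiges}, and one precomposes with a squeezing.

\begin{rem}
Theorem \ref{thm:flex} fails in codimension $2$. Take $M=\{\rho=1\}\subset\C^n$, $\alpha=\lambda$ and $k=1$. The map $(z,w)\mapsto(z/\sqrt{\rho(w)},\frac1{2\pi}\arg w)$ is a contactomorphism from the complement of $M$ onto $(\C^n\setminus0)\times\R/\Z$, and it takes the complement of $N(R)$ to $\{0<\rho<1/R\}\times\R/\Z$. A squeezing of $N(R)$ into $N(r)$ supported away from $M$ therefore contradicts \cite[Theorem 1.2]{EKP} as soon as $1/r-1/R>1$.
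\end{rem}

\subsection{Discussion}
Our starting point is an idea of Arlove \cite{Arlove}. A loop of contactomorphisms produces invariant quantities because it is central in the universal cover of the group, and it needs to be positive only along the Legendrian with which one measures. The main example in \cite{Arlove} is the loop $q\mapsto q+sv$ on $S^*\T^n$. Lifted to $S^*\R^n$, this loop ends at the deck transformation $v$, and deck transformations remain central in the relevant sense for any $X$. We prove Theorem \ref{thm:rigid} by comparing contactomorphisms with $v$. Centrality makes the outcome invariant under conjugation (step (c) in Section \ref{se:rigid}). Positivity is needed only along the microsupport of one explicit sheaf (Proposition \ref{prop:test}).

The overall scheme of that proof is the one of Sandon \cite{Sandon}, in which the central element is the period of the Reeb flow. We also use Givental's discriminant \cite{Givental}, the displacement argument of \cite{Ostrover}, and traces of sheaf kernels as in Chiu's work \cite{Chiu}. Other known extensions of \cite{EKP} concern non-integer radii \cite{Chiu,Fraser}, other prequantizations \cite{AM,Arlove2}, or balls in exotic contact spheres \cite{Uljarevic}. See \cite{survey} for a survey.\\

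Theorem \ref{thm:flex} also rests on loops that are positive only somewhere, but this time they are contractible. That a contractible positive loop produces a squeezing is the mechanism of \cite{EKP}. There the loop is parametrized by the circle $M$ itself, which makes no sense in higher dimensions. We use instead compactly supported loops, parametrized by a short Reeb segment. They are very positive on a shell and only slightly negative elsewhere, and we build them with a trick of Sikorav \cite{Sikorav} (see also \cite{BIP}). Somewhere positive contractible loops were recently studied from another angle in \cite{note}. Our loops also give new non-orderable prequantizations (Theorem \ref{thm:order}).

\subsection{Organization of the paper}
Section \ref{se:prelim} collects conventions and the results on sheaves that we quote. Theorem \ref{thm:flex} is proved in Section \ref{se:flex} and Theorem \ref{thm:rigid} in Section \ref{se:rigid}. Section \ref{se:order} contains the application to orderability, and Section \ref{se:open} describes what is left open. The Appendix deals with Darboux charts.

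\section{Preliminaries}\label{se:prelim}

\subsection{Hamiltonians and their lifts}\label{se:lifts}
On an exact symplectic manifold $(W,d\mu)$ the vector field of a Hamiltonian $K$ is defined by $\iota_{X_K}d\mu=-dK$, and its flow is denoted by $\phi_K^s$. On $(\C^k,d\lambda)$ the flow of $\rho$ is $e^{2\pi is}$.

Let $(S,\ker\alpha)$ be a closed contact manifold with Reeb vector field $R_\alpha$. Viewed as a contact Hamiltonian on $(S\times W,\alpha+\mu)$, the function $K$ generates the vector field
\[X_K+(K-\mu(X_K))R_\alpha.\]
The resulting contact isotopy, which we call the \emph{lift}, covers the Hamiltonian isotopy of $K$. Over a critical point $w$ of an autonomous $K$ it is the Reeb flow at speed $K(w)$. For $W=\C^k$ and compactly supported Hamiltonians, the time-one map of the lift depends only on the time-one map downstairs.

We often use that $\lambda$ is homogeneous: the pull-back of $\lambda$ by $\sqrt f\,w$ is $f\lambda(w)$ for every positive function $f$. Here $\lambda(w)$ denotes the form $\lambda$ in the variable $w$.

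\subsection{Twists}\label{se:twists}
Fix $R>0$ and endow $\R^2\times\C^k\ni(t,\tau,\zeta)$ with the form $d(\tau\,dt+R\lambda)$. Let $\psi=(\psi_t)_{t\in\R}$ be a Hamiltonian isotopy of $(\C^k,d\lambda)$ generated by $(K_t)$. The pull-back of $d\lambda$ by $(t,\zeta)\mapsto\psi_t(\zeta)$ is $d\lambda+d(K_t\circ\psi_t)\wedge dt$. Hence
\[\Tw_\psi(t,\tau,\zeta):=\big(t,\ \tau-RK_t(\psi_t(\zeta)),\ \psi_t(\zeta)\big)\]
is a symplectomorphism. It sends $\{\tau\geq0\}$ onto $\{\tau\geq-RK_t(\zeta)\}$.

\subsection{Sheaves}\label{se:sheaves}
Sheaves are objects of the bounded derived category with coefficients in $\F=\Z/2$. We denote the microsupport by $\MS$, and we put $F_Z=F\otimes\F_Z$ for a locally closed set $Z$. Below $P$ is a manifold, $\dot T^*P$ is the complement of the zero-section, $J$ is an open interval, and $(s,\sigma)$ are the coordinates on $T^*J$.

\begin{enumerate}[(S1)]
\item One has $\MS(F\boxtimes G)\subset\MS(F)\times\MS(G)$. If no non-zero element of $\MS(F)$ is opposite to an element of $\MS(G)$, then $\MS(F\otimes G)\subset\MS(F)+\MS(G)$. Without this assumption, every element of $\MS(F\otimes G)$ is, in local coordinates, a limit of sums of elements of $\MS(F)$ and $\MS(G)$ \cite[5.4.1, 5.4.14, 6.4.5]{KS}.
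\item If a map $f$ is proper on $\supp F$, every element of $\MS(Rf_!F)$ pulls back to an element of $\MS(F)$ at some point of the fiber \cite[5.4.4]{KS}.
\item A sheaf on $P\times J$ with microsupport in $\{\sigma=0\}$ is pulled back from $P$. A sheaf with microsupport in the zero-section has locally constant cohomology sheaves \cite[5.4.5, 2.7.8]{KS}.
\item If $T$ is a sheaf on $J$ with $\MS(T)\subset\{\sigma\leq0\}$, the restriction $R\Gamma([a,b];T)\to T_a$ is an isomorphism for all $a\leq b$ in $J$ \cite[2.7.2]{KS}.
\item Let $(\Phi_s)_{s\in\R}$ be a homogeneous Hamiltonian isotopy of $\dot T^*P$ with $\Phi_0=\id$, whose Hamiltonian $H$ has compact support modulo dilations. For every sheaf $F_0$ on $P$ there is a sheaf $F$ on $P\times\R$ that restricts to $F_0$ at $s=0$ and whose non-zero microsupport consists of covectors $(\Phi_s(\zeta),s,-H_s(\Phi_s(\zeta)))$ with $\zeta\in\MS(F_0)$ \cite[Theorem 3.7, Proposition 3.12]{GKS}.
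\end{enumerate}

\section{Proof of Theorem \ref{thm:flex}}\label{se:flex}

Write $\dim M=2m+1$ and let $2k$ be the codimension, so that $m\geq1$ and $k\geq2$. Let $\nu\subset\xi|_M$ be the symplectic orthogonal of $\xi\cap TM$ and fix a compatible complex structure $I$ on $\nu$. We identify a neighborhood of $M$ with a neighborhood of the zero-section of $\nu$, by a map whose differential along $M$ is the identity of $TM\oplus\nu$. We denote by $\pr$ the projection to $M$.

Let $\alpha$ be a contact form on $M$ inducing the given coorientation, and extend it to a contact form $\beta$ for $\xi$. The function $\rho_\alpha(w):=\pi\,d\beta(w,Iw)$ on $\nu$ depends only on $\alpha$, and $\rho_{f\alpha}=(f\circ\pr)\rho_\alpha$. For small $R$ we put $N_\alpha(R):=\{\rho_\alpha\leq R\}\subset V$.

For $T,A>0$ consider the following subsets of $\R\times\C^m\ni(t,y)$:
\[\cB:=\{|t|<T,\ \rho(y)<A\},\qquad \cB':=\{|t|<T,\ 0<\rho(y)<A/2k\}.\]
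An \emph{$\alpha$-chart} is an embedding $\iota$ of a neighborhood of some $\overline\cB$ into $M$ such that $\iota^*\alpha=dt+\lambda(y)$. We endow $\R\times\C^m\times\C^k$ with the contact form $\beta_0:=dt+\lambda(y)+\lambda(w)$.

\begin{prop}\label{prop:charts}\
\begin{enumerate}[1.]
\item Every point of $M$ lies in $\iota(\cB')$ for some $\alpha$-chart $\iota$.
\item If $(\alpha^\delta)$ is a smooth family of contact forms for $\xi\cap TM$ with $\alpha^0=\alpha$, every $\alpha$-chart belongs to a smooth family of $\alpha^\delta$-charts, defined for small $\delta$.
\item Every $\alpha$-chart $\iota$ extends to a contact embedding $\hat\iota$ of a neighborhood of $\overline\cB\times\{0\}$ into $V$ such that $\rho_\alpha\circ\hat\iota=\rho(w)+O(|w|^3)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:local}
Let $Q\subset\cB'$ be compact and let $\varepsilon>0$. For every sufficiently small $R$ there is a contact isotopy of $\cB\times\C^k$, compactly supported in $\{0<\rho(w)<2R\}$, whose time-one map sends $\{\rho(w)\leq R\}$ to a set on which
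\[\rho(w)\leq(1+\varepsilon)R\ \text{ everywhere}\quad\text{and}\quad\rho(w)\leq R/2\ \text{ over }Q.\]
\end{prop}

Proposition \ref{prop:charts} is proved in the Appendix and Proposition \ref{prop:local} in Section \ref{se:local}. We first derive the theorem from them. Let us write $\alpha\leadsto\alpha'$ if, for every $\varepsilon>0$ and all sufficiently small $R$, the set $N_\alpha(R)$ can be squeezed into $N_{\alpha'}((1+\varepsilon)R)$ by an isotopy compactly supported in $V\setminus M$. This relation is transitive.

\begin{cor}\label{cor:step}
Let $\iota$ be an $\alpha$-chart and let $f:M\to[0,1]$ be a smooth function supported in $\iota(\cB')$. Then $\alpha\leadsto(1+f)\alpha$.
\end{cor}

\begin{proof}
Let $Q\subset\cB'$ be a compact neighborhood of $\iota^{-1}(\supp f)$ and let $\varepsilon>0$. Use $\hat\iota$ as coordinates on $\mathcal U:=\hat\iota(\cB\times\{\rho(w)<\varepsilon_0\})$. We take $\varepsilon_0$ so small that $\rho_\alpha$ and $\rho(w)$ differ by a factor at most $1+\varepsilon$ on $\mathcal U$. All points close enough to $M$ at which $f\circ\pr\neq0$ lie in $\mathcal U$, over $Q$.

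For small $R$, apply Proposition \ref{prop:local} with $R':=(1+\varepsilon)R$ in place of $R$, and extend the isotopy by the identity outside $\mathcal U$. Note that $N_\alpha(R)\cap\mathcal U\subset\{\rho(w)\leq R'\}$. Let $z$ be a point of the image of $N_\alpha(R)$. If $z\notin\mathcal U$, then $\rho_\alpha(z)\leq R$ and $f(\pr(z))=0$. If $z\in\mathcal U$, then either $f(\pr(z))=0$ and $\rho(w)\leq(1+\varepsilon)R'$, or $z$ lies over $Q$ and $\rho(w)\leq R'/2$. In all cases $\rho_{(1+f)\alpha}(z)\leq(1+\varepsilon)^3R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Fix $\alpha$. By Proposition \ref{prop:charts} and compactness, there are $\alpha$-charts $\iota_1,\dots,\iota_p$ and smooth functions $f_i:M\to[0,1]$, supported in the sets $\iota_i(\cB_i')$, with $\sum f_i>0$. For $0<\delta<1$ define
\[\alpha_0:=\alpha,\qquad\alpha_i:=(1+\delta f_i)\,\alpha_{i-1}.\]
If $\delta$ is small, the second item of Proposition \ref{prop:charts} provides for each $i$ an $\alpha_{i-1}$-chart so close to $\iota_i$ that the image of $\cB_i'$ still contains $\supp f_i$. Fix such a $\delta$. Corollary \ref{cor:step} gives $\alpha_{i-1}\leadsto\alpha_i$ for all $i$, hence $\alpha\leadsto\alpha_p$.

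We have $\alpha_p\geq(1+2\varepsilon)\alpha$ for some $\varepsilon>0$. Put $q:=(1+\varepsilon)/(1+2\varepsilon)<1$. Then there is $R_0>0$ such that, for every $R\leq R_0$, the set $N_\alpha(R)$ can be squeezed into $N_{\alpha_p}((1+\varepsilon)R)\subset N_\alpha(qR)$ by an isotopy compactly supported in $V\setminus M$. Composing finitely many such isotopies squeezes $N_\alpha(R_0)$ into $N_\alpha(q^jR_0)$, for any $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}\label{se:local}
The hypothesis $k\geq2$ enters through the following lemma. It says that the flow of an arbitrarily large radial Hamiltonian can be reached at bounded cost, without touching a fixed ball.

\begin{lem}\label{lem:sikorav}
Let $k\geq2$ and $0<ka_0<a_1<a_2$. There is $C>0$ with the following property. For every smooth function $G$ of $\rho(\zeta)$ supported in $\{a_1\leq\rho\leq a_2\}\subset\C^k$, there is a smooth family of Hamiltonians $(K^\theta_u)_{\theta,u\in[0,1]}$, supported in a compact subset of $\{\rho>a_0\}$, such that
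\[|K^\theta_u|\leq C,\qquad K^0_u=0,\]
and the isotopy $(\chi^\theta_u)_{u\in[0,1]}$ generated by $K^\theta$ ends at $\chi_1^\theta=\phi_G^\theta$.
\end{lem}

\begin{proof}
Pick $a\in(a_0,a_1/k)$. The open sets $\{\rho(\zeta_i)>a\}$ cover the support of $G$. We can therefore write $G=G_1+\dots+G_k$, where $G_i$ is a function of $\rho(\zeta_1),\dots,\rho(\zeta_k)$ supported in
\[U_i:=\{\rho(\zeta_i)\geq a,\ \rho(\zeta)\leq a_2\}.\]
The flows of the $G_i$ commute. The sup norm of the Hamiltonian of a timewise product is at most the sum of the sup norms for the factors. So it suffices to treat one $G_i$.

Choose $j\neq i$, an integer $p\geq\max(1,\max|G_i|)$, and put $L:=3\sqrt{a_2/\pi}$. The function $-L\operatorname{Im}\zeta_j$ generates the translation at speed $L$ along the real axis of $\zeta_j$. Multiply it by a cut-off function that is equal to $1$ near the set swept out by $U_i$ during the time $[0,p]$ and has compact support in $\{\rho(\zeta_i)>a_0,\ |\operatorname{Im}\zeta_j|<L\}$. The resulting Hamiltonian is bounded by $L^2$, whatever $p$ is. Let $(b_u)$ be its flow and $b:=b_1$. The sets $U_i,b(U_i),\dots,b^p(U_i)$ are pairwise disjoint.

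Put $h_l^u:=b^l\phi_{G_i}^{\theta u/p}b^{-l}$ for $0\leq l\leq p$ and $u\in\R$. These maps commute. With $g:=\prod_{l=0}^{p-1}h_l^{p-l}$ we have
\[g\,b\,g^{-1}b^{-1}=h_0^p\,h_1^{-1}\cdots h_p^{-1}.\]
Consequently the isotopy
\[u\mapsto(g\,b_u\,g^{-1})\,b_u^{-1}\,(h_1^u\cdots h_p^u)\]
joins the identity to $h_0^p=\phi_{G_i}^\theta$. It depends smoothly on $\theta$ and is constant for $\theta=0$. The maps $h_l^u$ have disjoint supports, so its Hamiltonian is bounded by $2L^2+1$. We can take $C=k(2L^2+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
\textbf{First step: reduction to a symplectic problem.} On $\{y\neq0\}$ use the coordinates
\[t,\qquad\tau:=1/\rho(y),\qquad\hat y:=\sqrt\tau\,y\in S:=\{\rho=1\}\subset\C^m,\qquad\zeta:=\sqrt{\tau/R}\,w.\]
In these coordinates
\[\tau\beta_0=\lambda(\hat y)+\tau\,dt+R\lambda(\zeta),\qquad\rho(w)=R\rho(\zeta)/\tau.\]
The set $\{\rho(w)\leq R\}$ thus corresponds to $\Omega:=\{\tau\geq\rho(\zeta)\}\subset\R^2\times\C^k$. The part of $\cB\times\{0<\rho(w)<2R\}$ where $y\ne0$ is $S\times\mathcal O$, with
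\[\mathcal O:=\{|t|<T,\ \tau>1/A,\ 0<\rho(\zeta)<2\tau\}.\]
By Section \ref{se:lifts}, a Hamiltonian isotopy compactly supported in $\mathcal O$ lifts to a contact isotopy with the required support. The points with $y=0$ are then fixed, and they do not lie over $Q$. It remains to move $\Omega$ appropriately.

On $Q$ we have $|t|\leq T_1<T$ and $\tau_1\leq\tau\leq\tau_2$, with $\tau_1>2k/A$. Choose constants with
\[1/A<a_0,\qquad ka_0<a_1<\tau_1/2,\qquad a_2>2\tau_2.\]
Choose a non-decreasing smooth function $\kappa:\R\to[0,1]$ that equals $0$ for $t\leq-T_2$ and $1$ for $t\geq T_2$, where $T_1<T_2<T$, and such that $\kappa'>0$ on $[-T_1,T_1]$. Finally choose a smooth function $f\geq0$ supported in $[a_1,a_2]$ with
\begin{equation}\label{eq:large}
\kappa'(t)f(x)>\tau_2\quad\text{for }|t|\leq T_1\text{ and }\tau_1/2\leq x\leq2\tau_2.
\end{equation}
None of these choices depends on $R$.

\textbf{Second step: the loops.} Apply Lemma \ref{lem:sikorav} to $G:=f(\rho)/R$. The constant $C$ does not depend on $R$. Put
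\[\psi_t^\theta:=\phi_G^{-\theta\kappa(t)}\circ\chi^\theta_{\kappa(t)}.\]
This map is the identity when $|t|\geq T_2$ and when $\theta=0$. For fixed $\theta$, the loop $\psi^\theta$ is generated by
\[\kappa'(t)\big(-\theta G+K^\theta_{\kappa(t)}\circ\phi_G^{\theta\kappa(t)}\big).\]
Let $\Xi(t,\tau,\zeta):=(t,\tau+\rho(\zeta),e^{-2\pi it/R}\zeta)$ be the twist associated with the flow of $-\rho/R$. It preserves $t$ and $\rho(\zeta)$, and it sends $\{\tau\geq0\}$ onto $\Omega$. The maps
\[\Psi^\theta:=\Xi\circ\Tw_{\psi^\theta}\circ\Xi^{-1}\]
form a symplectic isotopy starting at the identity. By Section \ref{se:twists}, on $\Psi^\theta(\Omega)$ we have
\[\tau\geq\rho(\zeta)+\kappa'(t)\big(\theta f(\rho(\zeta))-CR\big),\]
and the term $CR$ can be omitted where $\rho(\zeta)\leq a_0$. With $\eta:=CR\max\kappa'/a_0$ we get
\begin{equation}\label{eq:image}
\tau\geq(1-\eta)\rho(\zeta)+\theta\kappa'(t)f(\rho(\zeta))\quad\text{on }\Psi^\theta(\Omega).
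\end{equation}
We take $R$ so small that $\eta<1/2$, $(1-\eta)a_0>1/A$ and $(1-\eta)^{-1}\leq1+\varepsilon$.

\textbf{Third step: cutting off.} The isotopy $\Psi^\theta$ is the identity outside a set $\mathcal C$ of the form $\{|t|\leq T_2,\ \zeta\in\mathcal S\}$, where $\mathcal S$ is a compact shell in $\{\rho>a_0\}$. The complement of $\mathcal C$ is connected, so the isotopy has a Hamiltonian that vanishes there. The set $\bigcup_\theta\Psi^\theta(\partial\Omega\cap\mathcal C)$ is compact, and by \eqref{eq:image} it lies in $\mathcal O$. Multiply the Hamiltonian by a function that equals $1$ near this set and has compact support in $\mathcal O$. The new isotopy $\overline\Psi{}^\theta$ agrees with $\Psi^\theta$ on $\partial\Omega$. Thus $(\Psi^\theta)^{-1}\overline\Psi{}^\theta$ is an isotopy fixing $\partial\Omega$, so it preserves $\Omega$, and $\overline\Psi{}^1(\Omega)=\Psi^1(\Omega)$.

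On this set \eqref{eq:image} gives $\rho(w)\leq R/(1-\eta)\leq(1+\varepsilon)R$. Suppose that one of its points lies over $Q$ and satisfies $\rho(w)>R/2$. Then $\tau_1/2\leq\rho(\zeta)\leq2\tau_2$, so that $\tau>\tau_2$ by \eqref{eq:large} and \eqref{eq:image}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{se:rigid}

In this section $V=S^*X\times\C^k$, $n=\dim X$, and $v\in\pi_1(X)$ is non-trivial. We put $Y=X\times\R^k$ and $\tY=\tX\times\R^k$, where $\tX$ is the universal cover. Covectors at $(q,x)$ are written $(p,\xi)$. Let $\varphi^t$ be the geodesic flow. The map that sends $(z,x+iy)\in V$ to the covector with components $(q,p)=\varphi^{x\cdot y/2}(z)$ and $(x,\xi)=(x,-y)$ pulls $p\,dq+\xi\,dx$ back to $\alpha+\lambda$. It identifies $V$ with the open subset $\{p\neq0\}$ of $S^*Y$.

A compactly supported contact isotopy $(g_s)$ of $V$ with $g_0=\id$ therefore lifts to a homogeneous Hamiltonian isotopy $(\hat g_s)$ of $\dot T^*\tY$ \emph{that commutes with all deck transformations}. Its Hamiltonian $H_s$ vanishes near $\{p=0\}$ and for large $|x|$. The map $\hat g_s$ depends only on $g_s$, since it is the only lift equal to the identity for large $|x|$. A function $h$ on $\C^k$ corresponds to $H=|p|\,h(x-i\xi/|p|)$, and we keep the notation $\phi_h^s$ for its flow on $V$.

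We call $\zeta\in\dot T^*\tY$ a \emph{$v$-discriminant point} of $g_s$ if $\hat g_s(\zeta)=v\zeta$. Theorem \ref{thm:rigid} will follow from the next statement.

\begin{thm}\label{thm:e}
Let $(g_s)_{s\in\R}$ be a compactly supported contact isotopy of $V$ with $g_0=\id$, locally constant in $s$ for large $|s|$. There is a function $e:\R\to\{0,1\}$ with the following properties.
\begin{enumerate}[1.]
\item It is constant on every open interval on which no $g_s$ has a $v$-discriminant point.
\item It is non-decreasing on every open interval on which $H_s\geq0$.
\item If $g_s=\id$ for all large $s$, then $e(s)=0$ for all large $s$.
\item Let $c>\ell(v)$ and let $h\geq0$ be a compactly supported function on $\C^k$ with $h\geq c$ on $\{|x|\leq1+3c,\ |y|\leq1\}$. If $g_s=\phi_h^s$ for $s$ near $[0,1]$, then $e(1)=1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose that $(\psi_s)$ is a compactly supported contact isotopy with $\psi_1(N(R))\subset Z(r)$. Fix $r'\in(r,\ell(v))$. A closed disc of area $r$ can be moved by a Hamiltonian isotopy of $\C$ into the half-disc $\{\rho<2r',\ \operatorname{Re}>0\}$, which has area $r'$. After cutting off and lifting this isotopy, we may assume that $w_1$ lies in the half-disc on the compact set $K:=\psi_1(N(R))$.

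We need two families of autonomous Hamiltonians on $\C^k$. For both of them, every fixed point of the time-$s$ map, $0<s\leq1$, will be a critical point. For such a Hamiltonian $h$, Section \ref{se:lifts} shows that $\phi_h^s$ has a $v$-discriminant point only if $sh(w)$ is the length of a closed geodesic in the class of $v$ for some critical point $w$.

These lengths form a set of measure zero, by Sard's theorem. Choose $c_1\in(\ell(v),R)$ outside this set. Choose a smooth function $\chi:[0,\infty)\to[0,c_1]$ equal to $c_1$ near $0$ and to $0$ on $[R,\infty)$, with $-1<\chi'\leq0$, whose only critical values are $0$ and $c_1$. For $\kappa\geq1$ put $h_\kappa:=\chi(\rho(w)/\kappa)$. No $\phi^1_{h_\kappa}$ has a $v$-discriminant point.

Next choose a compactly supported $b_1:[0,\infty)\to[0,\ell(v))$ with $-\frac12\leq b_1'\leq0$ and $b_1'=-\frac12$ on $[0,2r']$. Choose a compactly supported $b_2:[0,\infty)\to[0,1]$ with $\ell(v)|b_2'|<1$, equal to $1$ on a long interval starting at $0$. Put
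\[b(w):=b_1(\rho(w_1))\,b_2\big(\rho(w_2)+\dots+\rho(w_k)\big).\]
In time $1$, the flow of $b$ rotates $w_1$ and $(w_2,\dots,w_k)$ by less than a full turn. Since $0\leq b<\ell(v)$, no $\phi_b^s$ with $0\leq s\leq1$ has a $v$-discriminant point. If the interval is long enough, $\phi_b^1$ rotates $w_1$ by a half-turn on $K$, so that $\phi_b^1(K)\cap K=\emptyset$.

Fix $c\in(\ell(v),c_1)$, and take $\kappa_0\geq 1$ so large that $h:=(c/c_1)h_{\kappa_0}$ satisfies the assumption of the last item of Theorem \ref{thm:e}. We apply that theorem to the concatenation of the following paths, made stationary near the junctions.
\begin{enumerate}[(a)]
\item The flow of $h$, up to the time $c_1/c>1$. It ends at $\phi^1_{h_{\kappa_0}}$, and there $e=1$ by items 4 and 2.
\item The path $\phi^1_{h_\kappa}$, where $\kappa$ decreases from $\kappa_0$ to $1$. It has no $v$-discriminant points.
\item The path $\psi_s\phi^1_{h_1}\psi_s^{-1}$. It has no $v$-discriminant points either, because $\hat\psi_s$ commutes with $v$.
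\item The path $\phi_b^s\,\psi_1\phi^1_{h_1}\psi_1^{-1}$, whose Hamiltonian is non-negative.
\item The path $\phi_b^1\,\psi_1\phi^{1-s}_{h_1}\psi_1^{-1}$. The isotopy $\psi_1\phi^s_{h_1}\psi_1^{-1}$ is supported in $K$, and $\phi_b^1$ displaces $K$. So a $v$-discriminant point would lie over the complement of $K$ and would be one of $\phi_b^1$. Hence there is none.
\item The path $\phi_b^{1-s}$, which has no $v$-discriminant points.
\end{enumerate}
By items 1 and 2, the function $e$ stays equal to $1$ from the end of (a) onwards. The concatenation ends at the identity, and this contradicts item 3.
\end{proof}

\subsection{Proof of Theorem \ref{thm:e}}
Let $P:=(\tY\times\tY)/\pi_1(X)$. Its points are written $[q,x,q',x']$ and its covectors $(p,\xi,p',\xi')$. For $u\in\pi_1(X)$ let $\Delta_u\subset P$ be the image of the graph of $u$. It is a connected component of the preimage of the diagonal of $Y$, so it is a properly embedded connected submanifold of dimension $n+k$. We have $\Delta_v\cap\Delta_1=\emptyset$, and both lie in $D:=\{x=x'\}\subset P$.

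The conic Lagrangians
\[\Lambda_s:=\{(-\zeta,\hat g_s(\zeta))\}/\pi_1(X)\subset\dot T^*P\]
start at the conormal bundle of $\Delta_1$. Moreover $\Lambda_s$ meets the conormal bundle of $\Delta_v$ if and only if $g_s$ has a $v$-discriminant point. They are moved by $H_s$, viewed as a function of the second covector, and the part that moves is compact modulo dilations. We cut off this Hamiltonian outside a conic neighborhood of that part and apply (S5) to $\F_{\Delta_1}$. We obtain a sheaf $F$ on $P\times\R$ with $F_0=\F_{\Delta_1}$, whose non-zero microsupport consists of covectors
\begin{equation}\label{eq:SS}
(-\zeta,\zeta',s,\sigma)\quad\text{with}\quad\zeta'=\hat g_s(\zeta)\neq0,\qquad\sigma=-H_s(\zeta').
\end{equation}
By (S3) there is a compact set $C\subset P$ such that $F$ coincides with $\F_{\Delta_1\times\R}$ outside $C\times\R$.

\begin{prop}\label{prop:augmentation}
There is a morphism $\epsilon:F\to\F_{D\times\R}[n]$ whose restriction to $s=0$ is the Thom class of $\Delta_1$ in $D$.
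\end{prop}

\begin{proof}
Let $f:P\times\R\to X\times\R^k\times\R^k\times\R$ be the bundle projection that forgets $q'$. It is proper on $\supp F$. A covector pulled back by $f$ has $p'=0$, so it has $\sigma=0$ if it belongs to $\MS(F)$. By (S2) and (S3), the sheaf $Rf_!F$ is pulled back from $s=0$, where it is the constant sheaf on $\{x=x'\}$. Since $f^!=f^{-1}[n]$ with our coefficients, adjunction gives $\epsilon$. Its restriction to $s=0$ is adjoint to an isomorphism. It is therefore the non-zero element of $H^n_{\Delta_1}(D;\F)\cong\F$.
\end{proof}

Let $J$ be an open interval and let $a:P\times J\to J$ be the projection. Let $Z\subset P\times J$ be a locally closed set, with slices $Z_s$. We assume that $a$ is proper on $\overline Z\cap\supp F$, and that $Z\cap(D\times J)$ is a trivial bundle over $J$ whose fiber is a connected manifold of dimension $n+k$. Put $T_Z:=Ra_!(F_Z)$. Composing $\epsilon$ with integration along the fibers gives a morphism $T_Z\to\F_J[-k]$. On the stalks at $s$ it induces
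\[H_c^k(Z_s;F_s)\longrightarrow H_c^{n+k}(Z_s\cap D;\F)=\F,\]
and we denote by $e_Z(s)\in\{0,1\}$ the rank of this map. We define
\[e:=e_{\Delta_v\times\R}.\]

\begin{prop}\label{prop:monotone}
If $\MS(T_Z)\subset\{\sigma\leq0\}$, then $e_Z$ is non-decreasing. If $\MS(T_Z)$ lies in the zero-section, then $e_Z$ is constant.
\end{prop}

\begin{proof}
Let $s_0\leq s_1$. By (S4), a class in $H^k((T_Z)_{s_0})$ with non-zero image extends over $[s_0,s_1]$. The image of the extension is a constant section of $\F_J$, so it is non-zero at $s_1$. The second claim follows from (S3).
\end{proof}

\begin{prop}\label{prop:three}
The function $e$ satisfies items 1, 2 and 3 of Theorem \ref{thm:e}.
\end{prop}

\begin{proof}
Let $Z=\Delta_v\times J$. The microsupport of $\F_Z$ is the conormal bundle of $Z$, and $\sigma=0$ on it.

Suppose that there is no $v$-discriminant point for $s\in J$. Then the $P$-component of a covector \eqref{eq:SS} is never conormal to $\Delta_v$. By (S1) and (S2), $\MS(T_Z)$ lies in the zero-section.

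Suppose that $H_s\geq0$ for $s\in J$. Then $\sigma\leq0$ on $\MS(F)$, hence on $\MS(F_Z)$ by (S1) and on $\MS(T_Z)$ by (S2). In both cases Proposition \ref{prop:monotone} applies.

Suppose finally that $g_s=\id$ for $s\in J$. By \eqref{eq:SS} and (S3), $F$ has locally constant cohomology sheaves on $(P\setminus\Delta_1)\times J$. This set is connected, since $\Delta_1$ has codimension $n+k\geq2$, and $F$ vanishes on its part outside $C\times J$. So $F$ vanishes on all of it, and in particular on $\Delta_v\times J$.
\end{proof}

For the last item we compare $g_s$ with a motion along a shortest loop in the class of $v$. The inequality between the two Hamiltonians is required only along the microsupport of the test sheaf $\F_Z$ constructed below.

\begin{prop}\label{prop:test}
The function $e$ satisfies item 4 of Theorem \ref{thm:e}.
\end{prop}

\begin{proof}
Let $\gamma:\R\to\tX$ be a geodesic of speed $\ell(v)$ with $\gamma(0)=q_0$ and $\gamma(1)=vq_0$. Let $\Pi_s$ be the parallel transport along $\gamma$ from $\gamma(1)$ to $\gamma(s)$. For $q$ near $q_0$ put
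\[\theta_s(q):=\exp_{\gamma(s)}\big(s\,\Pi_s\exp_{vq_0}^{-1}(vq)\big).\]
Then $\theta_0\equiv q_0$ and $\theta_1(q)=vq$. Choose an open interval $J\supset[0,1]$, slightly larger than $[0,1]$, on which $g_s=\phi_h^s$. Choose an open ball $U$ around $q_0$, so small that its closure embeds in $X$ and $|\partial_s\theta_s|<c$ on $\overline U\times J$. Let $O:=\{|x|<1\}$ and define
\[Z_s:=\{[q,x,q',x']\ :\ q\in U,\ x\in O,\ q'=\theta_s(q),\ |x'-x|\leq c(2-s)\}.\]
The set $Z_s\cap D$ is a copy of $U\times O$, so $e_Z$ is defined.

\textbf{First: $e_Z(0)=1$.} The submanifold $Z_0\cap D$ of $D$ meets $\Delta_1$ transversally along $\{q_0\}\times O$. By Proposition \ref{prop:augmentation}, the map defining $e_Z(0)$ is the Gysin map $H_c^k(O)\to H_c^{n+k}(U\times O)$, which is an isomorphism.

\textbf{Second: $e_Z$ is non-decreasing.} In the local coordinates $q$, $x$, $q'-\theta_s(q)$, $x'-x$, $s$, the sheaf $\F_Z$ is the external product of $\F_{U\times O}$, of $\F_{\{0\}}$, and of the constant sheaf on the closed set $\{|x'-x|\leq c(2-s)\}$. By (S1), every element of $\MS(\F_Z)$ satisfies
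\[\sigma=-\langle p',\partial_s\theta_s(q)\rangle-c|\xi'|.\]
In particular it vanishes if its $P$-component does, and the same holds for $\MS(F)$.

Take a covector \eqref{eq:SS} with $\zeta'=(q',x',p',\xi')$, and an element of $\MS(\F_Z)$ at the same point with the opposite $P$-component. The sum of their $\sigma$-components is
\[-H(\zeta')+\langle p',\partial_s\theta_s(q)\rangle-c|\xi'|.\]
We claim that it is negative. If $|\xi'|\geq|p'|$, this follows from $H\geq0$, $\xi'\neq0$ and $|\partial_s\theta_s|<c$. If $|\xi'|<|p'|$, we use that $|x'|\leq1+3c$ on $\overline Z$, so that $H(\zeta')\geq c|p'|$.

Hence no non-zero element of $\MS(F)$ is opposite to an element of $\MS(\F_Z)$. By (S1) and (S2) we get $\MS(T_Z)\subset\{\sigma\leq0\}$, and Proposition \ref{prop:monotone} applies.

\textbf{Third: $e_Z(1)\leq e(1)$.} The set $Z_1\cap D$ is closed in $Z_1$ and open in $\Delta_v$. Restriction and extension by zero give maps
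\[H_c^k(Z_1;F_1)\to H_c^k(Z_1\cap D;F_1)\to H_c^k(\Delta_v;F_1),\]
and these commute with the maps to $\F$.
\end{proof}

\section{An application to orderability}\label{se:order}

Following Eliashberg and Polterovich \cite{EP}, write $\tilde f\preceq\tilde g$ in the universal cover of the contactomorphism group if $\tilde g\tilde f^{-1}$ is generated by a non-negative Hamiltonian. This relation is transitive and bi-invariant, and $\tilde f\preceq\tilde g$ holds as soon as $\tilde f$ and $\tilde g$ are generated by Hamiltonians $F\leq G$. A closed contact manifold is non-orderable if it has a contractible positive loop of contactomorphisms. The earlier examples come from \cite{EKP} and from the open book constructions of \cite{HS,Hedicke}. Lemma \ref{lem:sikorav} yields examples fibering over an arbitrary closed integral symplectic manifold. Let $\omega_{FS}$ be the Fubini--Study form for which lines have area $1$.

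\begin{thm}\label{thm:order}
Let $(B,\omega)$ be a closed integral symplectic manifold of positive dimension and let $k\geq2$. For all sufficiently large integers $N$, every prequantization of $(B\times\C P^{k-1},N\omega\oplus\omega_{FS})$ is non-orderable.
\end{thm}

\begin{proof}
Choose finitely many Darboux balls $\{\rho(y)<A_i\}$ in $(B,\omega)$. In each of them choose a function $f_i\geq0$ of $\rho(y)$, with compact support in $\{0<\rho(y)<A_i/k\}$, in such a way that $\sum f_i\geq2$ on $B$. Let $\alpha$ be the connection form of the prequantization, and let $\tilde\phi_F$ denote the class of the flow of an $\alpha$-Hamiltonian $F$ up to time $1$.

Over the $i$-th ball we can write $\alpha=N\lambda(y)+\lambda(z)$, with $z\in\{\rho=1\}\subset\C^k$. Where $y\neq0$, put $\hat y=y/\sqrt{\rho(y)}$ and $\zeta=z/\sqrt{\rho(y)}$. Then $\rho(\zeta)=1/\rho(y)>1/A_i$ and
\[\rho(\zeta)\,\alpha=N\lambda(\hat y)+\lambda(\zeta).\]
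So a Hamiltonian $K$ with compact support in $\{\rho(\zeta)>1/A_i\}$ lifts to the contact isotopy with $\alpha$-Hamiltonian $K/\rho(\zeta)$.

For $\Gamma>0$ apply Lemma \ref{lem:sikorav} to $G=\Gamma\rho(\zeta)f_i$, with $a_0=1/A_i$. The parameter $\theta$ provides a homotopy with fixed endpoints between the flow of $G$ and the isotopy generated by $K^1$. Hence $\tilde\phi_{\Gamma f_i}\preceq\tilde\phi_{C_i}$, for a constant $C_i$ independent of $\Gamma$ and $N$. With $C:=\sum C_i$ we get $\prod_i\tilde\phi_{\Gamma f_i}\preceq\tilde\phi_C$.

Take $\Gamma=C+1$. The flow of $\Gamma f_i$ preserves $\alpha$ and covers the flow of $\Gamma f_i/N$ on $(B,\omega)$, which tends to the identity as $N\to\infty$. The Hamiltonian of the timewise product of these flows therefore tends uniformly to $\Gamma\sum f_i$. For large $N$ it is at least $C+1$, so that $\tilde\phi_{C+1}\preceq\tilde\phi_C$. Thus $\tilde\phi_1^{-1}$ is generated by a non-negative Hamiltonian. The timewise product of this path with the Reeb flow is a contractible positive loop.
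\end{proof}

\section{Towards the exact threshold}\label{se:open}

For $k\geq2$, let $R_*(M,\alpha,k)$ be the supremum of the $R$ such that $N(R)$ can be squeezed into $N(r)$ for every $r>0$. Theorem \ref{thm:flex} shows that $R_*>0$ whenever $\dim M\geq3$. Theorem \ref{thm:rigid} shows that $R_*\leq\min_{v\neq1}\ell(v)$ for the cosphere bundle of a non-simply connected manifold. For the circle this upper bound is attained \cite{EKP}. We do not know whether it is attained in higher dimensions, even for flat tori, and we prove no upper bound when $X$ is simply connected. It is also natural to expect, in analogy with \cite{Chiu,Fraser}, that $N(R)$ cannot be squeezed into $N(r)$ for any $R>r\geq\min_{v\neq1}\ell(v)$. Our argument gives this only when some $\ell(v)$ lies between $r$ and $R$.

\section{Appendix: On Darboux charts}

All three items of Proposition \ref{prop:charts} are variations on Moser's method.

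\begin{proof}[Proof of Proposition \ref{prop:charts}]
1. By Darboux's theorem for contact forms \cite[Theorem 2.5.1]{Geiges}, the given point is the image of the origin under some $\alpha$-chart. The map $(t,y)\mapsto(t-\frac12d\lambda(y_0,y),y+y_0)$ preserves $dt+\lambda(y)$. After precomposing with it, for a small $y_0\neq0$, the point becomes the image of $(0,-y_0)\in\cB'$.

2. Write $\alpha^\delta=e^{u_\delta}\alpha$. For small $\delta$, the Reeb trajectories of $\alpha^\delta$ issued from $\iota(\{t=0\})$ sweep out a fixed neighborhood of $\iota(\overline\cB)$. Integrating along them, we find functions $H_\delta$ on this neighborhood with $dH_\delta(R_{\alpha^\delta})=-\partial_\delta u_\delta$. The contact vector field $X_\delta$ with $\alpha^\delta(X_\delta)=H_\delta$ satisfies $\mathcal L_{X_\delta}\alpha^\delta=-\partial_\delta\alpha^\delta$. Its flow pulls $\alpha^\delta$ back to $\alpha$, and we compose it with $\iota$.

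3. Multiply $\beta$ by $e^u$, where $u|_M=0$ and $du|_\nu=d\beta(R_\alpha,\cdot)|_\nu$. This does not change $\rho_\alpha$, and it makes the Reeb vector field of $\beta$ equal to $R_\alpha$ along $M$. Choose a unitary trivialization of $\nu$ over a neighborhood of $\iota(\overline\cB)$. We obtain coordinates $(t,y,w)$ in which $\rho_\alpha=\rho(w)$, and in which $\eta:=\beta-\beta_0$ and $d\eta$ vanish at all points of $\{w=0\}$. The radial homotopy formula in $w$ gives a function $f=O(|w|^2)$ with $\eta-df=O(|w|^2)$.

The forms $\beta_s:=\beta_0+s\eta$, $0\leq s\leq1$, are contact near $\{w=0\}$. Let $W_s\in\ker\beta_s$ be defined by $\iota_{W_s}d\beta_s=df-\eta$ on $\ker\beta_s$, and put $X_s:=W_s-fR_{\beta_s}$. Then $\eta+\mathcal L_{X_s}\beta_s$ vanishes on $\ker\beta_s$, so the time-one map of $(X_s)$ sends $\ker\beta_0$ to $\ker\beta$. Since $X_s=O(|w|^2)$, this map differs from the identity by $O(|w|^2)$. It is the required embedding $\hat\iota$.
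\end{proof}

\end{document}
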